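# Einstein four-manifolds with symmetry: one Killing field suffices, and the optimal curvature bound for torus actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** T. Liu proved that a T²-invariant Einstein metric with nonnegative sectional curvature on a closed simply connected four-manifold is symmetric. We prove the same conclusion assuming only one Killing field. The main step needs no symmetry: a nonnegatively curved, simply connected, closed Einstein four-manifold containing any piece of a totally geodesic flat surface is S²×S². For torus actions we also replace sec ≥ 0 by the optimal negative lower bound, which is attained by the Page metric.

## 1. Introduction

Let (M⁴,g) be connected with Ric = Λg. Call it *standard* if it is homothetic to the round S⁴, the Fubini–Study CP², or the product of two round 2-spheres of equal radius. A well-known conjecture says that M is standard if it is closed and simply connected with sec ≥ 0. Since Λ is a sum of three sectional curvatures,

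$$\sec\ge-\kappa\Lambda\quad\Longrightarrow\quad \sec\le(1+2\kappa)\Lambda. \tag{1}$$

### Previous results

Here M is closed and simply connected, with Euler characteristic χ and signature τ.

* Gursky and LeBrun [GL] proved the conjecture when the intersection form is nonzero and definite.
* Liu [L] proved it for T²-invariant metrics.
* Under *strictly* positive curvature, L. Cheng [C] proved it when χ ≤ 3, and hence, by Hsiang–Kleiner [HK], when there is a Killing field. Gursky and Malchiodi [GM] proved it when sec > 0 and 2χ − 3|τ| ≤ 4.
* Li and Sun [LS], and independently Broder and Lafuente [BL], proved the following with no curvature assumption.

> **(U)** An Einstein metric with an effective isometric T²-action on S⁴, CP², S²×S² or $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ is standard or homothetic to the Page metric.

The papers [LS, BL, O] also construct toric Einstein manifolds with arbitrarily large χ. So (U) fails without a topological or curvature hypothesis.

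### New results

The first theorem weakens Liu's torus to one Killing field. It also weakens sec > 0 to sec ≥ 0 in Cheng's Killing field theorem.

**Theorem A.** *Let (M⁴,g) be a complete Einstein manifold with sec ≥ 0. Suppose some open subset carries a nonzero Killing field. Then M is flat or its universal cover is standard.*

By *a flat* in M we mean a totally geodesic isometric immersion of a nonempty open subset of the Euclidean plane, however small. The next theorem assumes no symmetry.

**Theorem B.** *Let (M⁴,g) be closed, simply connected and Einstein, with sec ≥ 0.*

1. *If M contains a flat, then it is the standard S²×S².*
2. *If 2χ − 3|τ| ≤ 5, in particular if χ ≤ 3, then it is the standard S⁴ or CP².*

Part 2 extends the theorems of [C] and [GM] to nonnegative curvature.

The third theorem allows negative curvature. Let ν = 0.2817… be the positive root of ν⁴ + 4ν³ − 6ν² + 12ν − 3, and put

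$$\kappa_P=\frac{\nu^2(3+\nu^2)}{3(1-\nu^4)}=0.0819\ldots<\frac1{12}.$$

**Theorem C.** *Let (M⁴,g) be closed, simply connected and Einstein.*

1. *Suppose M has an effective isometric action of T², or one of S¹ without isolated fixed points. If sec ≤ Λ, then M is standard.*
2. *Suppose M has an effective isometric T²-action. If sec ≥ −Λ/12, then M is standard or homothetic to the Page metric. In particular, sec > −κ_PΛ implies that M is standard, and κ_P is the largest constant with this property.*

By (1), each part of Theorem C contains Liu's theorem. Result (U) is used only in part 2.

The conjecture without symmetry is not settled here. I recall an announcement of a proof of it by OpenAI, which I cannot confirm or reference, and nothing below relies on it. The full conjecture would contain Theorems A and B, but not Theorem C.

## 2. Preliminaries

In Sections 2–5, M is closed, simply connected and oriented, with Ric = 3g and volume V. We write Δ = −∇\*∇.

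The curvature operator is (I+W⁺) ⊕ (I+W⁻) on Λ⁺ ⊕ Λ⁻. For orthonormal e₁, e₂ we have e₁∧e₂ = (ω⁺+ω⁻)/√2 with unit forms ω^± ∈ Λ^±. Every pair of unit forms arises this way, and

$$\sec(e_1,e_2)=1+\tfrac12\big(\langle W^+\omega^+,\omega^+\rangle+\langle W^-\omega^-,\omega^-\rangle\big). \tag{2}$$

Write the eigenvalues of W^± in increasing order as

$$-x_\pm,\qquad \tfrac12(x_\pm-d_\pm),\qquad \tfrac12(x_\pm+d_\pm),\qquad\text{where } 0\le d_\pm\le 3x_\pm .$$

Put u_± = |W^±|/√6, using the Hilbert–Schmidt norm. Then

$$2|W^\pm|^2=3x_\pm^2+d_\pm^2,\qquad u_\pm\le x_\pm,\qquad \min\sec=1-\tfrac12(x_++x_-). \tag{3}$$

We use the following known facts.

**Analyticity.** Einstein metrics are real analytic in normal coordinates [DK].

**Weitzenböck formula** [D]. For W = W^±,

$$\Delta W=6W-6W^2+2|W|^2I. \tag{4}$$

The refined Kato inequality [GL] states that |∇W|² ≥ (5/3)|∇|W||². Pair (4) with W and use tr W³ = 3 det W ≤ 6u³. Wherever u = u_± is positive, this gives

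$$u\Delta u\ \ge\ \tfrac1{15}|\nabla W|^2+6u^2(1-u)\ \ge\ \tfrac23|\nabla u|^2+6u^2(1-u). \tag{5}$$

**Hitchin's theorem** [B, Theorem 13.30]. If W⁺ ≡ 0 or W⁻ ≡ 0, then M is the standard S⁴ or CP².

**The Gursky–LeBrun gap** [GL]. If W^± ≢ 0, then ∫|W^±|² ≥ 6V, with equality only if ∇W^± ≡ 0.

We have 2χ ± 3τ = (2π²)⁻¹∫(|W^±|² + 3). So if neither W⁺ nor W⁻ vanishes identically, then

$$V\le\frac{2\pi^2}{9}\,(2\chi-3|\tau|). \tag{6}$$

If moreover τ = 0 and equality holds, then M is symmetric. The only symmetric M with both W^± nonzero is the standard S²×S².

## 3. A flat forces the product metric

**Lemma 1.** *Suppose u₊ + u₋ ≤ 2 near a point p, and u₊(p) = u₋(p) = 1. Then M is the standard S²×S².*

*Proof.* Near p the functions a_± = u_± − 1 are analytic, and S = a₊ + a₋ ≤ 0. Since 6u(1−u) = −6a − 6a², inequality (5) gives, near p,

$$\Delta S\ \ge\ \tfrac12\big(|\nabla a_+|^2+|\nabla a_-|^2\big)-6(a_+^2+a_-^2).$$

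Suppose a₊ and a₋ do not both vanish identically near p. Let k ≥ 1 be the smaller of their orders of vanishing at p. In normal coordinates with radius r,

$$\Delta S\ge Q+O(r^{2k-1}),$$

where Q ≥ 0 is a nonzero homogeneous polynomial of degree 2k − 2. Hence S vanishes to some order m ≤ 2k.

The leading homogeneous part S_m of S is nonzero and nonpositive, so m ≥ 2. Divide the last inequality by r^{m−2} and let r → 0 along rays. This shows that the Euclidean Laplacian of S_m is nonnegative. Thus S_m is subharmonic and attains its maximum 0 at the origin. Hence S_m ≡ 0, a contradiction.

Therefore u_± ≡ 1 near p, and (5) gives ∇W^± = 0 there. By analyticity M is symmetric, and both W^± are nonzero. ∎

### Proof of Theorem B(1)

We have Λ > 0, since otherwise M would be flat, closed and simply connected. Normalize Λ = 3. By (3),

$$u_++u_-\le x_++x_-\le2.$$

Let Z be the compact set where x₊ + x₋ = 2.

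**Step 1: an inequality on Z.** We use Berger's device of examining a minimum of the sectional curvature. At a point of Z, choose unit eigenforms ω^± for the eigenvalues −x_±. Extend them by radial parallel transport. The function (2) has a minimum at that point, so its Laplacian there is nonnegative. By (3) and (4),

$$\langle(\Delta W^\pm)\omega^\pm,\omega^\pm\rangle=-6x_\pm-3x_\pm^2+d_\pm^2 .$$

Hence

$$d_+^2+d_-^2\ \ge\ 12+3x_+^2+3x_-^2\qquad\text{on } Z. \tag{7}$$

Suppose x₊ = x₋ = 1 at some point. There (7) and d_± ≤ 3x_± give d_± = 3, so u_± = 1, and Lemma 1 finishes the proof.

Otherwise, compactness gives c > 0 with |x₊ − 1| ≥ c on Z. We show that this is impossible.

**Step 2: extending the flat.** Let Π ⊂ T_pM be a tangent plane of the flat, and let ι = exp_p|_Π. The equations ι\*g = g_Eucl and ∇dι = 0 hold near 0. By analyticity they hold on all of Π ≅ ℝ².

Thus e_i = dι(∂_i), i = 1, 2, are parallel orthonormal fields along ι spanning planes of curvature zero. The associated forms ω^± are parallel along ι. They minimize (2), so W^±ω^± = −x_±ω^± and ι(ℝ²) ⊂ Z.

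Since ℝ² is connected, after reversing the orientation if necessary we have x₊ ≥ 1 + c and x₋ ≤ 1 along ι. Then (7) and d₋ ≤ 3x₋ give

$$d_+^2\ge 12+3x_+^2-6x_-^2\ge 9 .$$

**Step 3: a bounded connection form.** The rank-two bundle E = (ω⁺)^⊥ ⊂ ι\*Λ⁺ is parallel and W⁺-invariant. The eigenvalues λ₁, λ₂ of W⁺|_E differ by d₊ ≥ 3. So E has a smooth orthonormal eigenframe η₁, η₂ over ℝ².

Write ∇η₁ = α ⊗ η₂. Differentiating W⁺η₁ = λ₁η₁ gives

$$(\lambda_1-\lambda_2)\,\alpha=\langle(\nabla W^+)\eta_1,\eta_2\rangle .$$

Since M is compact, |α| ≤ C on ℝ² for some constant C.

**Step 4: its curvature.** Complete e₁, e₂ to an oriented orthonormal frame. The curvature operator sends e₁∧e₂ to

$$\tfrac1{\sqrt2}\big((1-x_+)\omega^++(1-x_-)\omega^-\big)=(1-x_+)\,e_3\wedge e_4 .$$

So R(e₁,e₂) kills e₁ and e₂, and rotates the normal plane with speed ±(x₊ − 1). The bundle E is spanned by e₁∧e₃ + e₄∧e₂ and e₁∧e₄ + e₂∧e₃, so it is rotated with the same speed.

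Thus dα(∂₁,∂₂) = ±(x₊ − 1), and the sign is constant by continuity. Stokes' theorem on a disc of radius R gives cπR² ≤ 2πRC. This is false for large R. ∎

## 4. Manifolds without flats

In Sections 4 and 5 we assume sec ≥ 0, so that sec ≤ 3. We need the equality cases of two classical comparison theorems (see [CE]).

**Lemma 2 (strips).** *Let c: [0,ℓ] → M be a unit-speed geodesic, and let E be a parallel unit normal field along it. Put c_s(t) = exp_{c(t)}(sE(t)). If M contains no flat, then c_s has length less than ℓ for all small s > 0.*

*Proof.* Along each geodesic s ↦ c_s(t), let J be the Jacobi tensor with J(0) = I and J′(0) = 0. It is invertible on a uniform interval [0,s₀]. The symmetric tensor A = J′J⁻¹ satisfies A(0) = 0 and

$$A'=-A^2-R(\cdot,\partial_s)\partial_s\le0.$$

So A ≤ 0. The field Y = ∂_t c_s satisfies Y′ = AY, so |Y| is nonincreasing in s and |Y| ≤ 1.

Suppose c_{s₁} has length ℓ for some s₁ ∈ (0,s₀]. Then ⟨AY,Y⟩ = 0 for s ≤ s₁, so ∇_sY = AY = 0. Hence ∂_s and Y are orthonormal. By the Jacobi equation they span a plane of curvature zero.

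Since R(·,Y)Y is positive semidefinite, it follows that R(∂_s,Y)Y = 0. Therefore ∇_s∇_tY = 0. As ∇_tY vanishes at s = 0, it vanishes for all s ≤ s₁. So (s,t) ↦ c_s(t) is a flat. ∎

**Lemma 3 (hinges).** *Let v, w ∈ T_pM be linearly independent, and suppose exp(tv) and exp(tw), 0 ≤ t ≤ 1, are minimizing. If d(exp v, exp w) = |v − w|, then M contains a flat.*

*Proof.* By Toponogov's theorem, the Euclidean comparison angle at p of the triple (exp sv, p, exp tw) is nonincreasing in s and t. It is also at most ∠(v,w). The hypothesis therefore gives

$$d(\exp sv,\exp tw)=|sv-tw|\qquad\text{for all } s,t\in(0,1].$$

By Rauch's theorem, exp_p does not increase lengths near 0. So for small s and t it maps the segment [sv,tw] isometrically onto a geodesic.

Through each point av + bw with a, b > 0 small, such segments pass in an open set of directions ξ. The map ι = exp_p|_{span(v,w)} satisfies |dι(ξ)|² = |ξ|² and ∇dι(ξ,ξ) = 0 for those ξ. Both identities are quadratic in ξ, so they hold for all ξ. ∎

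The next lemma is Klingenberg's estimate, with Lemma 2 in place of strict positivity.

**Lemma 4.** *If M contains no flat, then its injectivity radius i is at least π/√3.*

*Proof.* Suppose i < π/√3. Since sec ≤ 3, Klingenberg's lemma gives a closed unit-speed geodesic c of length 2i. Its normal holonomy lies in SO(3), so there is a periodic parallel unit normal field along c. By Lemma 2, the closed curves c_s have length less than 2i for small s > 0.

Thus c_s lies in the open ball of radius i about c_s(0). It lifts under exp_{c_s(0)} to a curve that starts at 0 and stays in the ball of radius i.

Since i < π/√3, the differential of exp is uniformly invertible on closed balls of radius i. So the lifts are uniformly Lipschitz. As s → 0, a subsequence converges to a lift of c that starts at 0 and stays in the closed ball of radius i. By uniqueness of lifts this is t ↦ tc′(0), which leaves that ball. This is a contradiction. ∎

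### Proof of Theorem B(2)

Normalize Λ = 3 as before. Since S²×S² has 2χ − 3|τ| = 8, part 1 shows that M contains no flat. So Lemma 4 applies.

We now use the volume estimate of L. Cheng [C], and include a short proof. In polar coordinates about a point, for r < π/√3, let θ be the volume density and A the shape operator of the distance spheres.

Since sec ≥ 0, the tensor U = r⁻¹I − A is nonnegative. The Riccati equation becomes

$$U'=-2U/r+U^2+R(\cdot,\partial_r)\partial_r .$$

Hence m = tr U satisfies m′ ≤ −2m/r + m² + 3.

The function y = θ/r² has y(0) = 0, y′(0) = 1 and y′/y = 1/r − m. Therefore

$$y''/y=-m'-2m/r+m^2\ge-3 .$$

By Sturm comparison, y ≥ sin(√3 r)/√3. Thus

$$V\ \ge\ 2\pi^2\int_0^{\pi/\sqrt3}\frac{r^2\sin(\sqrt3\,r)}{\sqrt3}\,dr=\frac{2\pi^2}{9}(\pi^2-4).$$

If neither W⁺ nor W⁻ vanished identically, (6) would give 2χ − 3|τ| ≥ π² − 4 > 5. So one of them vanishes, and Hitchin's theorem applies.

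Finally, χ ≤ 3 means that (χ,|τ|) is (2,0) or (3,1). Both satisfy 2χ − 3|τ| ≤ 5. ∎

## 5. Circle actions

**Proposition 5.** *If sec ≥ 0, χ ≥ 4, and S¹ acts effectively and isometrically on M, then M contains a flat.*

*Proof.* Let X be the generating Killing field. The fixed set is a disjoint union of isolated points and closed totally geodesic surfaces, and its Euler characteristic is χ [K]. Each surface contributes at most 2. So one of the following three cases occurs. They are the equality cases of arguments of Frankel, Hsiang–Kleiner [HK] and Grove–Searle [GS], respectively.

**Case 1: there are two fixed surfaces.** Let c be a shortest geodesic between them. After parallel transport along c, their tangent planes lie in one three-dimensional normal space. So some parallel unit normal field E is tangent to both surfaces. The curves c_s of Lemma 2 join the two surfaces, so they are no shorter than c. By Lemma 2 there is a flat.

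**Case 2: there are four isolated fixed points p₁, …, p₄.** At each p_i the isotropy representation has coprime weights a, b ≥ 1. The quotient S³/S¹ of the unit tangent sphere has metric

$$dr^2+\frac{\sin^2r\cos^2r}{a^2\cos^2r+b^2\sin^2r}\,d\psi^2\ \le\ dr^2+\sin^2r\cos^2r\,d\psi^2 ,$$

where 0 ≤ r ≤ π/2 and ψ ∈ ℝ/2πℤ. The right side is the round sphere of radius 1/2. So distances in S³/S¹ are at most π/2, and triangles have perimeter at most π.

Choose minimizing geodesics from p_i to p_j, with initial directions v_{ij}. Put

$$\theta_i^{jk}=\min_{z\in S^1}\angle(v_{ij},\,z\cdot v_{ik}).$$

The three such angles at each p_i sum to at most π. So all twelve sum to at most 4π.

Rotating a minimizing geodesic between fixed points gives another one. By Toponogov's theorem, θ_i^{jk} is therefore at least the corresponding angle of the Euclidean comparison triangle of p_i, p_j, p_k. The twelve comparison angles sum to 4π. So each θ_i^{jk} equals its comparison angle.

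All these angles are at most π/2. Hence no comparison triangle is degenerate, and all the angles are positive. Lemma 3 gives a flat.

**Case 3: there are a fixed surface N and two isolated fixed points p, q.** Let γ: [0,l] → M be a unit-speed minimizing geodesic from p to q. Along γ, X is a nonzero Jacobi field vanishing at both ends. So X ⊥ γ′, and X ≠ 0 on (0,l). Put h(t) = d(γ(t),N).

*The function h is concave.* Fix t ∈ (0,l), and let c: [0,ℓ] → M be a unit-speed shortest geodesic from N to γ(t).

Along c, X is a Jacobi field orthogonal to c′. We have X(0) = X″(0) = 0, and X′(0) is a nonzero vector normal to N. The field X has no zero on (0,ℓ), because c minimizes, and X(ℓ) ≠ 0. So n = X/|X| extends smoothly to [0,ℓ], with n(0) ⊥ N and n′(0) = 0.

Write γ′(t) = a c′(ℓ) + bY₀, where Y₀ is a unit vector orthogonal to c′(ℓ) and n(ℓ). Solve the linear equation

$$Y'=-\beta n,\qquad \beta=\langle Y,n'\rangle,\qquad Y(\ell)=Y_0 .$$

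Then Y is a unit field orthogonal to c′ and n. In particular, Y(0) is tangent to N.

Define f by f′ = 2β/|X| and f(ℓ) = 0. It is smooth on [0,ℓ] because β(0) = 0. Put T = Y + fX, so that T′ = βn + fX′.

Write R(T,T) = ⟨R(T,c′)c′,T⟩. The Jacobi equation for X and the identity ⟨Y,X′⟩ = β|X| give

$$|T'|^2-R(T,T)=-3\beta^2-R(Y,Y)+\big(2f\langle Y,X'\rangle+f^2\langle X,X'\rangle\big)' .$$

The expression in parentheses vanishes at both ends.

Let λ(s) be the length of the curve

$$r\longmapsto\exp_{c(r)}\Big(s\big(bT(r)+a\tfrac r\ell c'(r)\big)\Big),\qquad 0\le r\le \ell. \tag{8}$$

This curve joins N to γ(t+s). So λ(s) ≥ h(t+s), with equality at s = 0. The variation formulas give

$$\lambda'(0)=a,\qquad \lambda''(0)=-b^2\int_0^\ell\big(3\beta^2+R(Y,Y)\big)\,dr\le0. \tag{9}$$

Thus at every interior point, h has a smooth upper support function with nonpositive second derivative. So h is concave.

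*The function h is constant.* The initial directions of shortest geodesics from p to N form an S¹-invariant set. Every vector in T_pM has S¹-average zero, since p is an isolated fixed point. So one of these directions makes an angle at most π/2 with γ′(0).

By first variation, the right derivative of h at 0 is nonpositive. By concavity, h is nonincreasing. The same argument at q shows that h is nondecreasing.

*Conclusion.* Since h is constant, λ has a minimum at s = 0. By (9), a = 0, b = ±1 and β ≡ 0. So f ≡ 0 and T = Y is parallel. The curves (8) are then those of Lemma 2, and their lengths are at least ℓ. Hence M contains a flat. ∎

### Proof of Theorem A

Since sec ≥ 0, we have Λ ≥ 0. If Λ = 0, then M is flat.

If Λ > 0, rescale so that Λ = 3 and pass to the universal cover, which is compact. On a simply connected analytic Riemannian manifold, a Killing field on a connected open set extends globally [N]. So the isometry group is compact of positive dimension, and it contains a circle.

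If χ ≤ 3, apply Theorem B(2). If χ ≥ 4, apply Proposition 5 and Theorem B(1). ∎

## 6. Allowing negative curvature

We now prove Theorem C, and no longer assume sec ≥ 0. If Λ ≤ 0, Bochner's formula makes every Killing field parallel. This is impossible for a nonzero field, since χ > 0. So we may normalize Λ = 3.

We recall the structure of a toric Einstein manifold from [OR] and [L, §§2–4]; see also [BL, §2].

* The orbit space Σ is a disc with χ geodesic edges and χ right-angled corners.
* Σ lifts to a totally geodesic surface in M. So its Gauss curvature is a sectional curvature of M.
* Over the i-th edge, of length l_i, lies a totally geodesic 2-sphere. Its metric is ds² + f_i(s)²dϑ², with 0 ≤ s ≤ l_i and ϑ ∈ ℝ/2πℤ. Call its area A_i.
* Let 4π²φ be the area of the orbits. Then φ > 0 in the interior, φ = 0 on ∂Σ, and Δ_Σφ = −6φ. The inward normal derivative of φ on the i-th edge is f_i.

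In particular, the first Dirichlet eigenvalue of Σ is 6. Integrating the equation for φ gives

$$\frac1{2\pi}\sum_iA_i=\sum_i\int_0^{l_i}f_i\,ds=6\int_\Sigma\phi=\frac{3V}{2\pi^2}. \tag{10}$$

Relations of this kind between volume and the areas of fixed surfaces go back to Gibbons and Hawking [GH]. The same boundary fluxes are used in [LS].

**Lemma 6.** *Let K be the maximum of the sectional curvature. Under either symmetry hypothesis of Theorem C(1),*

$$3KV\ge4\pi^2\chi. \tag{11}$$

*Proof.* In the toric case, Gauss–Bonnet gives KA_i ≥ 4π for each of the χ spheres. Now use (10).

In the circle case, let X be the Killing field. Since ∇X is skew-symmetric, |∇X|² ≥ 2|∇|X||². So away from the fixed surfaces N_j, Bochner's formula gives

$$\Delta\log|X|=\frac{|\nabla X|^2-2|\nabla|X||^2}{|X|^2}-3\ \ge\ -3 .$$

Integrate outside tubes of radius ε about the N_j, and let ε → 0. This gives 3V ≥ 2π∑ Area(N_j). By Gauss–Bonnet,

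$$K\sum_j\operatorname{Area}(N_j)\ge2\pi\sum_j\chi(N_j)=2\pi\chi .$$

Together these give (11). ∎

By Hitchin's theorem we may assume from now on that neither W⁺ nor W⁻ vanishes identically. Then (6) and (11) give

$$K\ \ge\ \frac{6\chi}{2\chi-3|\tau|}\ \ge\ 3. \tag{12}$$

### Proof of Theorem C(1)

If K ≤ 3, then (12) forces τ = 0 and equality in (6). So M is the standard S²×S². ∎

### Proof of Theorem C(2)

By (1), −1/4 ≤ sec ≤ 7/2. Since M is not the round sphere, Bishop's theorem gives V < 8π²/3. Then (11) gives χ < 7.

Inequality (12) gives 3|τ| ≤ 2χ/7 < 2, so τ = 0. As χ ≡ τ mod 2, we have χ ∈ {2, 4, 6}.

If χ ≤ 4, then by [OR] M is diffeomorphic to S⁴, S²×S² or $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, and (U) applies.

It remains to exclude χ = 6. In that case Σ is a right-angled geodesic hexagon, so its total curvature is −π. Its curvature is at least −1/4, and therefore

$$\operatorname{Area}(\Sigma)\ge4\pi. \tag{13}$$

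We contradict this by bounding the perimeter and the inradius of Σ.

**The perimeter is less than 11.2.** Put k = √(7/2). Each f = f_i vanishes at both ends of its interval with inward derivative 1, and satisfies

$$-k^2f\le f''\le f/4 .$$

Sturm comparison gives l_i ≥ π/k and f(s) ≥ sin(ks)/k for s ≤ π/k. The same holds from the other end.

Put m_i = l_i − π/k. The middle interval [π/(2k), l_i − π/(2k)] has length m_i, and f ≥ 1/k at its endpoints. On that interval the maximum principle gives

$$f(s)\ge\frac{\cosh\big((s-l_i/2)/2\big)}{k\cosh(m_i/4)} .$$

Integrating over the three intervals,

$$\int_0^{l_i}f_i\,ds\ \ge\ \frac2{k^2}+\frac4k\tanh\frac{m_i}4 .$$

By (10) and Bishop's bound, the six integrals sum to less than 4. Since tanh is subadditive on [0,∞),

$$\tanh\Big(\frac14\sum_i m_i\Big)<\frac k4\Big(4-\frac{24}7\Big)=\frac1{\sqrt{14}}<0.268<\tanh(0.275).$$

So ∑m_i < 1.1. The perimeter is therefore 6π/k + ∑m_i < 10.1 + 1.1 = 11.2.

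**The inradius is less than R = 1.05.** Otherwise the interior of Σ contains an open metric ball of radius R. By domain monotonicity and S.-Y. Cheng's eigenvalue comparison [Ch], the disc of radius R and constant curvature −1/4 then has first Dirichlet eigenvalue at least 6.

We have 2 sinh(R/2) < 1.1. So the area density 2 sinh(r/2) of that disc lies between r and 1.05r. The function 1 − r²/R² has Euclidean Rayleigh quotient 6/R². Its quotient on the curved disc is thus at most 1.05·6/R² < 6, a contradiction.

**Conclusion.** Every interior point of Σ is joined to ∂Σ by a shortest segment. The corners are convex, so this segment meets an open edge orthogonally. Jacobi field comparison along these segments gives

$$\operatorname{Area}(\Sigma)\le 11.2\int_0^R\cosh(r/2)\,dr<11.2\cdot1.1=12.32<4\pi .$$

This contradicts (13). So M is standard or homothetic to the Page metric.

**Optimality.** With Λ = 3, the Page metric [P] has the Taub–NUT–de Sitter form

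$$g=(n^2-r^2)\Big(\frac{dr^2}{P}+d\vartheta^2+\sin^2\vartheta\,d\varphi^2\Big)+\frac{4n^2P}{n^2-r^2}(d\psi+\cos\vartheta\,d\varphi)^2 ,$$

where

$$P=r^4+(1-6n^2)r^2+n^2-3n^4,\qquad n^2=\frac{1+\nu^2}{3+6\nu^2-\nu^4},\qquad |r|\le\nu n .$$

Its Weyl tensors W^± have eigenvalues (−x_±, −x_±, 2x_±), with

$$x_\pm=\frac{4n^3-n}{(n\pm r)^3}>0.$$

The sum x₊ + x₋ is even and convex in r. So it is largest at r = ±νn, where it equals 2(1+3ν²)/(1−ν⁴). By (3), the minimum sectional curvature is

$$1-\frac{1+3\nu^2}{1-\nu^4}=-3\kappa_P .$$

Thus the Page metric satisfies sec ≥ −κ_PΛ, with equality somewhere. Since κ_P < 1/12, the last sentence of Theorem C follows. ∎
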